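\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Pp}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\Sym}{{\mathfrak S}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
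\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Log canonical places, Kac--Moody zastava spaces\\ and Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Z^d$ be the space of based maps of degree $d$ from $\Pp^1$ to the flag scheme of a symmetrizable Kac--Moody algebra. We show that the factorization map of $Z^d$ is flat, as conjectured by Braverman, Finkelberg and Gaitsgory, and that the components of its central fiber correspond to log canonical places of the Schubert divisor. We deduce that the Coulomb branch of any quiver without loops is the affine closure of $Z^d$.
\end{abstract}

\section{Introduction}

Let $\g$ be a symmetrizable Kac--Moody algebra over $\C$, with simple roots indexed by $I$, and let $X$ be its Kashiwara flag scheme. For $d\in\N^I$, the based maps $\Pp^1\to X$ of degree $d$ form a scheme of finite type $Z^d$, called the open zastava space. Pulling back the Schubert divisors of $X$ defines the factorization map $\pi:Z^d\to\A^d$, where $\A^d$ is a space of colored configurations of dimension $|d|=\sum d_i$. If $\g$ is finite dimensional, the central fiber $F^d$ of $\pi$ is an intersection of two opposite semi-infinite orbits in the affine Grassmannian. It has pure dimension $|d|$, and its components are the open Mirkovi\'c--Vilonen cycles \cite{MV}.

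In \cite[Conjecture~2.27]{BFG}, A.~Braverman, M.~Finkelberg and D.~Gaitsgory conjectured that $\pi$ is flat for every $\g$, so that $F^d$ always has pure dimension $|d|$. They treated the affine case, and they used this property to realize the crystal $B(\infty)$ on the components of the central fibers. See \cite{BV} for further results on affine Mirkovi\'c--Vilonen cycles. Later, Braverman, Finkelberg and H.~Nakajima proved that the Coulomb branch of an unframed quiver gauge theory is $Z^d$ for a Dynkin quiver, and a partial compactification of $Z^d$ for an affine quiver \cite[Section~3]{BFN2}. The case of a general quiver was left open; see also the survey \cite{Fi}.

In this paper we settle both questions.
\begin{itemize}
\item The map $\pi$ is flat for every symmetrizable $\g$ (Theorem~\ref{th:flat}).
\item The components of $F^d$ correspond to log canonical places of the Schubert divisor, computed on the finite dimensional Schubert cells (Theorem~\ref{th:comp}).
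\item For every quiver without loops, the Coulomb branch is $\Spec\C[Z^d]$, and $Z^d$ is an open subset of it whose complement has codimension at least two (Theorem~\ref{th:coulomb}). Framed quivers reduce to this case (Corollary~\ref{cor:framed}).
\end{itemize}

The points of $F^d$ over finite fields are counted by Gindikin--Karpelevich formulas \cite{BFK}, so the Macdonald formula of \cite{BPGR} should give another approach to its dimension. We use no point count.

The argument goes as follows. In section~3, we compare $F^d$ with a contact locus in the arc space of a Schubert cell. The idea of comparing spaces of maps with arc spaces is well known, see \cite{Dr,BNS}. By the theory of \cite{Mu,ELM}, flatness then follows from the log canonicity of an explicit hypersurface, which we check in section~5 in Bott--Samelson coordinates. In section~4, flatness allows us to compute $\C[Z^d]$ over the points of codimension one of $\A^d$, and to compare it with the Coulomb branch by the method of \cite{BFN1,BFN2}.

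\section{Notations and definitions}

All schemes are over $\C$. We write $\alpha_i$, $\alpha_i^\vee$ and $s_i$ for the simple roots, coroots and reflections, $e_i$ and $f_i$ for the Chevalley generators, and $W$ for the Weyl group. We put $m_{ij}=-\langle\alpha_i^\vee,\alpha_j\rangle$ for $i\neq j$, and we denote by $(\epsilon_i)$ the standard basis of $\N^I$.

Fix fundamental weights $\varpi_i$. For $\lambda\in\bigoplus\N\varpi_i$, let $V(\lambda)$ be the simple module with highest weight vector $v_\lambda$, and let $V(\lambda)^\vee$ be its restricted dual. Let $\sigma_i$ and $\tau_i$ be the weight vectors of $V(\varpi_i)^\vee$ dual to $v_{\varpi_i}$ and $f_iv_{\varpi_i}$. Each $i\in I$ gives an action $\varphi_i$ of $\mathrm{SL}_2$ on these modules.

Let $U$ be the pro-unipotent group of negative roots. For a commutative algebra $M$, possibly without unit, we have $U(M)=\exp\big(\prod_{\beta>0}\g_{-\beta}\otimes M\big)$. The linear form $\sigma_i$ is $U$-invariant, and there is a homomorphism $\chi_i:U\to\mathbb G_a$ such that
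\begin{equation}\label{eq:chi}
\tau_i\circ u=\tau_i+\chi_i(u)\,\sigma_i\qquad(u\in U).
\end{equation}

We use the following standard properties of the flag scheme $X$; see \cite{Ka}, \cite[Section~2]{BFG} and, for the finite dimensional cells, \cite{Ku}.

\begin{enumerate}[label=(X\arabic*)]
\item A morphism $Y\to X$ is given by line bundles $\cL_i$ on $Y$ and a homomorphism of graded rings $\bigoplus_\lambda V(\lambda)^\vee\to\bigoplus_\lambda H^0(Y,\cL_\lambda)$ such that $V(\varpi_i)^\vee$ generates $\cL_i$. Here $\cL_\lambda=\bigotimes\cL_i^{\otimes\langle\alpha_i^\vee,\lambda\rangle}$. The first ring is generated by the $V(\varpi_i)^\vee$. The highest weight vectors define a point $o\in X$.
\item The scheme $X$ is the disjoint union of the cells $X^w=Uwo$, for $w\in W$. The section $\sigma_i$ vanishes nowhere on $X^w$ if $s_i$ does not occur in $w$, and vanishes identically on $X^w$ otherwise. The orbit map $U\to X^e$ is an isomorphism.
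\item Let $w=s_{i_1}\cdots s_{i_\ell}$ be a reduced expression, let $C_w=\C^\ell$, and put
$$b(z)=b_{i_1}(z_1)\cdots b_{i_\ell}(z_\ell),\qquad b_i(z)=\varphi_i\begin{pmatrix}z&-1\\1&0\end{pmatrix}.$$
With $U^w=U\cap wUw^{-1}$, the map $(u,z)\mapsto u\,b(z)\,o$ is an isomorphism from $U^w\times C_w$ onto the open subset $wX^e$. It sends $U^w\times\{0\}$ onto $X^w$. The schemes $U$ and $U^w$ are spectra of polynomial rings.
\end{enumerate}

We call $z_1,\dots,z_\ell$ the Bott--Samelson coordinates, and we denote by $q:wX^e\to C_w$ the projection. On $wX^e$, the divisor of $\sigma_i$ is the pull-back by $q$ of the divisor of the polynomial
$$g_i(z)=\sigma_i\big(b(z)v_{\varpi_i}\big).$$
For $j\ne i$, the group $\varphi_j(\mathrm{SL}_2)$ fixes both $v_{\varpi_i}$ and $\sigma_i$. Hence $g_i=1$ if $i$ does not occur in the word, and $g_i=z_k$ if it occurs only in position $k$.

\begin{defi}
For a $\C$-algebra $R$, let $Z^d(R)$ be the set of morphisms $f:\Pp^1_R\to X$ that send the section $\infty$ to $o$, and whose line bundles $\cL_i$ have degree $d_i$.
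\end{defi}

By \cite[Section~2]{BFG}, this functor is represented by a scheme of finite type. Let $t$ be the coordinate of $\Pp^1$. For $f\in Z^d(R)$, there is a unique identification $\cL_i\simeq\cO(d_i\infty)$ for which $Q_i:=f^*\sigma_i$ is a monic polynomial of degree $d_i$. Then $f^*\sigma$ is a polynomial for each $\sigma\in V(\varpi_i)^\vee$, and $P_i:=f^*\tau_i$ has degree less than $d_i$. The coefficients of all the $f^*\sigma$ are regular functions on $Z^d$, and they determine $f$. So $Z^d$ has a monomorphism to an affine scheme, and in particular it is separated.

\begin{defi}
Let $\A^d$ be the affine space of families $(Q_i)_{i\in I}$ of monic polynomials of degrees $d_i$. The factorization map $\pi:Z^d\to\A^d$ sends $f$ to $(Q_i)$. The central fiber $F^d$ is its fiber over $(t^{d_i})$.
\end{defi}

Finally, let $Y$ be a smooth variety. A divisorial valuation of $Y$ is a valuation $v=k\ord_E$, where $k$ is a positive integer and $E$ is a prime divisor on a smooth birational model $Y'\to Y$. Its log discrepancy is $A(v)=k(1+\ord_EK_{Y'/Y})$. A pair $(Y,D)$ is log canonical if $A(v)\geq v(D)$ for all such $v$. In that case we call $v$ a log canonical place if equality holds.

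We write $LY$ for the arc scheme of a scheme $Y$. For a smooth variety, a closed cylinder in $LY$ is the inverse image of a closed subset of a jet scheme, and its codimension is the codimension of that subset.

\begin{prop}[{\cite[Section~2]{ELM}, \cite{dFEI}}]\label{prop:ELM}
Let $Y$ be a smooth variety, and let $\Gamma\subset LY$ be an irreducible closed cylinder that does not dominate $Y$. The order of vanishing along the generic arc of $\Gamma$ is a divisorial valuation, whose center is the closure of the image of $\Gamma$ in $Y$.

For each divisorial valuation $v$, there is a largest irreducible closed cylinder $\Gamma(v)$ with valuation $v$. Its codimension is $A(v)$.
\end{prop}

\section{Arcs and the factorization map}

The goal of this section is to establish the next two theorems.

\begin{teo}\label{th:flat}
The scheme $Z^d$ is smooth and irreducible of dimension $2|d|$, and $\pi:Z^d\to\A^d$ is flat and surjective. In particular, every fiber of $\pi$ is a local complete intersection of pure dimension $|d|$.
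\end{teo}

\begin{teo}\label{th:comp}
Let $d\neq0$ and $w\in W$. The following sets are in bijection:
\begin{enumerate}[label=(\roman*)]
\item the irreducible components of $F^d$ whose general point $f$ satisfies $f(0)\in X^w$;
\item the log canonical places $v$ of $\big(C_w,\sum_i\operatorname{div}g_i\big)$ that are centered at the origin and satisfy $v(g_i)=d_i$ for all $i$.
\end{enumerate}
They are empty if $\ell(w)>|d|$.
\end{teo}

We begin with two known decompositions. We include the proofs because we need their explicit form.

\begin{lem}\label{lem:birk}
If a commutative algebra $M$ is the direct sum, as a vector space, of two subalgebras $M'$ and $M''$, then the product $U(M')\times U(M'')\to U(M)$ is bijective.
\end{lem}

\begin{proof}
Filter $U$ by the height of the roots. The successive quotients are central vector groups, for which the claim is the hypothesis. So the two factors exist and are unique modulo each step of the filtration, and we pass to the limit.
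\end{proof}

\begin{prop}[{\cite[Section~2]{BFG}}]\label{prop:fact}
\begin{enumerate}[label=(\roman*)]
\item Let $d=d'+d''$. Let $D\subset\A^{d'}\times\A^{d''}$ be the open subset where $Q'=\prod Q_i'$ and $Q''=\prod Q_i''$ are coprime; it is \'etale over $\A^d$. Then $Z^d\times_{\A^d}D$ is isomorphic over $D$ to $(Z^{d'}\times Z^{d''})|_D$, in such a way that
$$P_i/Q_i=P_i'/Q_i'+P_i''/Q_i''.$$
\item The scheme $Z^{n\epsilon_i}$ is the variety of coprime pairs $(P_i,Q_i)$, with $Q_i$ monic of degree $n$ and $\deg P_i<n$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) For a monic $Q\in R[t]$, let $M_Q$ be the algebra of functions on $\Pp^1_R\setminus\{Q=0\}$ that vanish at $\infty$. Partial fractions give $M_{Q'Q''}=M_{Q'}\oplus M_{Q''}$. Outside the zeros of $Q'Q''$, a map $f$ is of the form $n\cdot o$ with $n\in U(M_{Q'Q''})$. By Lemma~\ref{lem:birk} we can write, uniquely,
$$n=u''n'=u'n'',\qquad u',n'\in U(M_{Q'}),\quad u'',n''\in U(M_{Q''}).$$
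The maps $n'\cdot o$ on $\{Q'\neq0\}$ and $(u'')^{-1}f$ on $\{Q''\neq0\}$ glue to a based map $f'$ with polynomials $Q_i'$. We get $f''$ in the same way.

Conversely, $f'$ and $f''$ determine $u'$ and $u''$ by the equation $n'(n'')^{-1}=(u'')^{-1}u'$, and then $u''f'$ and $u'f''$ glue to $f$. Lastly, $P_i/Q_i=\chi_i(n)$ by \eqref{eq:chi}. The two expressions of $n$ show that the components of $\chi_i(n)$ in $M_{Q'}$ and $M_{Q''}$ are $\chi_i(n')$ and $\chi_i(n'')$.

(ii) By (X2) and (X3), such a map takes its values in $X^e\cup s_iX^e\simeq U^{s_i}\times\Pp^1$. Its first component is constant, because $U^{s_i}$ is affine. Its second component is $(Q_i:P_i)$.
\end{proof}

Next we study the deformations of a based map.

\begin{prop}\label{prop:def}
The scheme $Z^d$ is smooth. Moreover, let $f\in Z^d(\C)$ with $f(0)\in wX^e$, let $N\geq1$, and let $S=\Spec\C[t]/(t^N)$. Then there is a finite dimensional subspace $\Lambda$ of the Lie algebra of $U(\cO_S)$ such that the map
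$$\Psi:(f',\eta)\longmapsto q\big(\exp(\eta)\cdot f'|_S\big),$$
from a neighborhood of $(f,0)$ in $Z^d\times\Lambda$ to the jet scheme $\Hom(S,C_w)$, is smooth at $(f,0)$.
\end{prop}

\begin{proof}
Let $\cE=f^*\Omega_X$. By (X3) it is a locally free sheaf on $\Pp^1$, in general of infinite rank. Let $\m$ be the cotangent space of $U$ at the identity. The action of $U$ gives a map
$$a:\cE\longrightarrow\m\otimes\cO_{\Pp^1}.$$
It is an isomorphism over $f^{-1}(X^e)$, which contains $\infty$, so it is injective.

A line bundle on $\Pp^1$ has an injective resolution of length one, given by its rational sections and their polar parts. Hence $\Ext^2(-,\cO(n))=0$, and
\begin{equation}\label{eq:ext}
a^*:\Ext^1(\m\otimes\cO,\cO(n))\longrightarrow\Ext^1(\cE,\cO(n))\quad\text{is surjective for all }n.
\end{equation}
For $n=-1$, the source is a product of copies of $H^1(\Pp^1,\cO(-1))=0$. So $\Ext^1(\cE,\cO(-1))=0$.

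Consider a deformation of $f$ over an Artin local ring, and an extension of this ring with kernel $\C$. Based liftings exist locally on $\Pp^1$, because $X$ is covered by spectra of polynomial rings. They form a torsor under $\mathcal Hom(\cE,\cO(-\infty))$. The first cohomology group of this sheaf injects into $\Ext^1(\cE,\cO(-1))=0$, so there is a global lifting. Thus $Z^d$ is smooth at $f$, with tangent space $\Hom(\cE,\cO(-\infty))$.

We now claim that the map
\begin{equation}\label{eq:onto}
\Hom(\cE,\cO(-\infty))\oplus\Hom(\m\otimes\cO,\cO_S)\longrightarrow\Hom(\cE,\cO_S),\qquad(\phi,\eta)\longmapsto\phi|_S+\eta\circ a
\end{equation}
is surjective. Let $\partial$ denote the connecting maps of the exact sequence
$$0\to\cO(-1-N)\to\cO(-\infty)\to\cO_S\to0,$$
and let $\psi\in\Hom(\cE,\cO_S)$. By \eqref{eq:ext}, we have $\partial\psi=a^*c$ for some $c\in\Ext^1(\m\otimes\cO,\cO(-1-N))$. Since $\Ext^1(\m\otimes\cO,\cO(-1))=0$, we have $c=\partial\eta$ for some $\eta$. Then $\partial(\psi-\eta\circ a)=0$, which proves the claim.

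The space $\Hom(\m\otimes\cO,\cO_S)$ is the Lie algebra of $U(\cO_S)$. Near $0$, the sheaf $f^*q^*\Omega_{C_w}$ is a direct summand of $\cE$. So $\Hom(\cE,\cO_S)$ surjects onto the tangent space of $\Hom(S,C_w)$ at $q\circ f|_S$. This tangent space is finite dimensional, so by \eqref{eq:onto} we can choose $\Lambda$ such that the differential of $\Psi$ at $(f,0)$ is surjective.
\end{proof}

The singularities of the Schubert divisor enter through the following lemma.

\begin{lem}\label{lem:contact}
Let $d\neq0$, and let $\Gamma^d\subset LC_w$ be the closed cylinder of arcs along which $g_i$ has order at least $d_i$ for all $i$. Its irreducible components are the cylinders $\Gamma(v)$ such that $A(v)=|d|$ and $v(g_i)=d_i$ for all $i$. In particular, they all have codimension $|d|$.
\end{lem}

\begin{proof}
Let $\Gamma$ be a component of $\Gamma^d$. It does not dominate $C_w$, so it has a divisorial valuation $v$, and $v(g_i)\geq d_i$. Then $\Gamma\subset\Gamma(v)\subset\Gamma^d$, so $\Gamma=\Gamma(v)$. The cylinder $\Gamma^d$ is defined by $|d|$ equations, and the pair $(C_w,\sum\operatorname{div}g_i)$ is log canonical by Proposition~\ref{prop:lc}. Hence
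$$|d|\geq\operatorname{codim}\Gamma=A(v)\geq\sum_iv(g_i)\geq|d|,$$
and all these numbers are equal. Conversely, if $A(v)=|d|$ and $v(g_i)=d_i$ for all $i$, then $\Gamma(v)$ is an irreducible closed cylinder of codimension $|d|$ contained in $\Gamma^d$. So it is a component.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:flat}]
We may assume $d\neq0$. Let $f\in F^d(\C)$, choose $w$ with $f(0)\in wX^e$, and apply Proposition~\ref{prop:def} with $N=\max d_i$. Let $J\subset\Hom(S,C_w)$ be the set of jets on which $g_i\equiv0\bmod t^{d_i}$ for all $i$. It has pure codimension $|d|$ by Lemma~\ref{lem:contact}.

Since $\sigma_i$ is $U$-invariant, $\Psi(f',\eta)$ lies in $J$ if and only if $t^{d_i}$ divides the polynomial $Q_i$ of $f'$ for all $i$. As $Q_i$ is monic of degree $d_i$, this means that $f'\in F^d$. So $\Psi^{-1}(J)=F^d\times\Lambda$ near $(f,0)$, and the smoothness of $\Psi$ gives
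$$\dim_fF^d=\dim_fZ^d-\dim\A^d.$$
Both $Z^d$ and $\A^d$ are smooth, so $\pi$ is flat at $f$.

By translation, $\pi$ is flat along the fiber over any configuration supported at one point. Near an arbitrary fiber, Proposition~\ref{prop:fact}(i) shows that $\pi$ is a product of such maps, after an \'etale base change. Therefore $\pi$ is flat.

It follows that every connected component of $Z^d$ meets the locus where $\prod Q_i$ has simple roots. By Proposition~\ref{prop:fact}, after ordering the roots, this locus is the product of an open subset of $\C^{|d|}$ by $(\C^*)^{|d|}$. So $Z^d$ is irreducible of dimension $2|d|$.

For surjectivity, it is enough to see that all central fibers are nonempty. Let $w$ be the product of all simple reflections in some order. The $g_i$ are then the coordinates of $C_w$, so there is an arc along which $g_i=t^{d_i}$. It gives a point of $F^d$ by Lemma~\ref{lem:arcs} below, whose proof does not use the theorem.
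\end{proof}

Let $L^dX\subset LX$ be the locally closed subscheme of arcs on which $\sigma_i$ is $t^{d_i}$ times a generator, for all $i$. We define $L^dC_w$ in the same way with the $g_i$.

\begin{lem}\label{lem:arcs}
The map $LU\times F^d\to L^dX$, which sends $(u,f)$ to $u$ times the germ of $f$ at $0$, is an isomorphism.
\end{lem}

\begin{proof}
We construct the inverse on the open subsets of $L^dX$ given by the charts $wX^e$. Let $\gamma$ be an $R$-point of one of them. It is given by linear maps $\gamma_i:V(\varpi_i)^\vee\to R[[t]]$, each with image generating the unit ideal, and we normalize them by $\gamma_i(\sigma_i)=t^{d_i}$. Over $R((t))$ the arc lies in $X^e$. So there is a unique $n\in U(R((t)))$ such that $\gamma_i=t^{d_i}nv_{\varpi_i}$ for all $i$.

By Lemma~\ref{lem:birk}, we can write uniquely $n=un_-$ with $u\in U(R[[t]])$ and $n_-\in U(t^{-1}R[t^{-1}])$. The coordinates of
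$$u^{-1}\gamma_i=t^{d_i}n_-v_{\varpi_i}$$
lie in $R[[t]]\cap t^{d_i}R[t^{-1}]$, so they are sections of $\cO(d_i\infty)$ on $\Pp^1_R$. They generate this line bundle along $t=0$, because $u$ acts invertibly on $V(\varpi_i)^\vee\otimes R[[t]]$. They generate it elsewhere, because one of them is $t^{d_i}$. They satisfy the relations of (X1), because they do so after inverting $t$. Hence they define a point $f\in F^d(R)$, and $\gamma\mapsto(u,f)$ is the inverse map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:comp}]
The schemes $LU$ and $LU^w$ are spectra of polynomial rings, so a product with one of them does not change the set of irreducible components. The cell $X^w$ is $U$-stable. By Lemma~\ref{lem:arcs}, the set (i) is then in bijection with the set of components of $L^dX$ whose generic arc starts in $X^w$.

By (X3), the arcs of $L^dX$ that start in $wX^e$ form an open subscheme isomorphic to $LU^w\times L^dC_w$. So the set (i) is in bijection with the set of components of $L^dC_w$ that lie over the origin. By Lemma~\ref{lem:contact}, $L^dC_w$ is open and dense in $\Gamma^d$, and these components correspond to the valuations in (ii).

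Finally, the arcs that start at the origin have codimension $\ell(w)$ in $LC_w$. They can contain a cylinder of codimension $|d|$ only if $\ell(w)\leq|d|$.
\end{proof}

\section{Coulomb branches}

We first compute $\C[Z^d]$ for any symmetrizable $\g$. Write $Q_i=\prod_{r=1}^{d_i}(t-x_{i,r})$. Let $O=\C[x_{i,r}]$, let $K$ be its field of fractions, and let $\Sym=\prod_i\Sym_{d_i}$, so that $\C[\A^d]=O^{\Sym}$. We put
$$\widetilde Z=Z^d\times_{\A^d}\Spec O,\qquad\cB=\C[\widetilde Z]=\C[Z^d]\otimes_{O^\Sym}O,\qquad y_{i,r}=P_i(x_{i,r})\in\cB.$$
The functions $x_{i,r}$ and $y_{i,r}$ are the coordinates of \cite{FKMM}. For a family of integers $\lambda=(\lambda_{i,r})$, we write $y^\lambda=\prod y_{i,r}^{\lambda_{i,r}}$.

The main case is $d=\epsilon_i+\epsilon_j$, where we omit the index $r$. In finite type it is computed in \cite{BDF}. Theorem~\ref{th:comp} lets us treat all Cartan matrices at once.

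\begin{lem}\label{lem:ranktwo}
Let $i\neq j$ and $\xi=x_j-x_i$. Then
$$\C[Z^{\epsilon_i+\epsilon_j}]=\bigoplus_{k,l\in\Z}\C[x_i,x_j]\;\xi^{-\min(m_{ji}k,\,m_{ij}l)}\,y_i^ky_j^l.$$
\end{lem}

\begin{proof}
Let $d=\epsilon_i+\epsilon_j$ and $Z=Z^d$. By Proposition~\ref{prop:fact}, the open subset $\{\xi\neq0\}$ of $Z$ is the spectrum of $\C[x_i,x_j,\xi^{-1},y_i^{\pm1},y_j^{\pm1}]$. The torus of $\g$ acts on $Z$. It fixes $x_i$ and $x_j$, and it scales $y_i$ and $y_j$ by independent characters. So $\C[Z]$ is spanned by elements $h\,y_i^ky_j^l$ with $h\in\C[x_i,x_j,\xi^{-1}]$. As $Z$ is smooth and irreducible, such an element is regular if and only if it has no pole along the components of $\{\xi=0\}$.

By translation, $\{\xi=0\}\simeq\A^1\times F^d$. Let $f$ be a general point of a component of $F^d$, and let $w$ be such that $f(0)\in X^w$. Both $s_i$ and $s_j$ occur in $w$ by (X2), and $\ell(w)\leq2$ by Theorem~\ref{th:comp}. So $w=s_is_j$ or $w=s_js_i$. For each of these elements, $g_i$ and $g_j$ are the coordinates of $C_w=\C^2$, and the order of vanishing at the origin belongs to the set (ii) of Theorem~\ref{th:comp}. Hence both cases occur.

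Suppose that $w=s_is_j$, so that $b(z)=b_i(z_1)b_j(z_2)$. The vector $f_jv_{\varpi_j}$ is a highest weight vector of weight $m_{ij}$ for $\varphi_i(\mathrm{SL}_2)$. Therefore
$$b(z)v_{\varpi_i}=z_1v_{\varpi_i}+f_iv_{\varpi_i},\qquad b(z)v_{\varpi_j}=z_2v_{\varpi_j}+z_1^{m_{ij}}f_jv_{\varpi_j}+\text{terms of lower weight}.$$
Near $(f,0)$, the universal map $Z\times\A^1\to X$ takes its values in $wX^e$. Let $(u,z_1,z_2)$ be its components. Comparing the divisors of $\sigma_i$ and $\sigma_j$, we get $z_1=c_1(t-x_i)$ and $z_2=c_2(t-x_j)$, where $c_1$ and $c_2$ are units at $(f,0)$. By \eqref{eq:chi},
$$\frac{y_i}{t-x_i}=\chi_i(u)+\frac1{z_1},\qquad\frac{y_j}{t-x_j}=\chi_j(u)+\frac{z_1^{m_{ij}}}{z_2}.$$
Taking residues at $t=x_i$ and at $t=x_j$, we see that $y_i$ and $y_j/\xi^{m_{ij}}$ are units at $f$. The corresponding component of $\{\xi=0\}$ dominates the diagonal $x_i=x_j$. So $h\,y_i^ky_j^l$ has no pole along it if and only if $\ord_\xi h+m_{ij}l\geq0$.

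In the same way, $w=s_js_i$ gives the condition $\ord_\xi h+m_{ji}k\geq0$.
\end{proof}

\begin{prop}\label{prop:ring}
We have $\cB\otimes_OK=K[y^{\pm1}]$ and $\cB=\bigcap_\p\cB_\p$, where $\p$ runs over the primes of height one of $O$. The rings $\cB_\p$ are the following.
\begin{enumerate}[label=(\alph*)]
\item If $\p$ contains no difference of two distinct variables, then $\cB_\p=O_\p[y^{\pm1}]$.
\item If $\p=(x_{i,r}-x_{i,s})$, then $\cB_\p=O_\p\big[y^{\pm1},\,(y_{i,r}-y_{i,s})/(x_{i,r}-x_{i,s})\big]$.
\item If $\p=(\xi)$ with $\xi=x_{j,s}-x_{i,r}$ and $i\neq j$, then
$\cB_\p=\bigoplus_\lambda O_\p\,\xi^{-\min(m_{ji}\lambda_{i,r},\,m_{ij}\lambda_{j,s})}\,y^\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{prop:fact}(i), over $O_\p$ the scheme $\widetilde Z$ is the pull-back of a product of spaces $Z^{\epsilon_k}=\C\times\C^*$, together with one factor $Z^{2\epsilon_i}$ in case (b), and one factor $Z^{\epsilon_i+\epsilon_j}$ in case (c). Let $y'$ denote the coordinates attached to these factors. The formula of Proposition~\ref{prop:fact}(i) gives $y_{k,n}=y'_{k,n}\,h(x_{k,n})$, where $h(t)$ is the product of the $t-x_{k,n'}$ that belong to the other factors. Here $h(x_{k,n})$ is a unit of $O_\p$. This gives the description of $\cB\otimes K$ and (a). With Lemma~\ref{lem:ranktwo}, it also gives (c).

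In case (b), Proposition~\ref{prop:fact}(ii) gives the stated ring with $y'$ in place of $y$, since the divided difference is the coefficient of $t$ in $P_i'$. This ring does not change when the two coordinates are multiplied by units of $O_\p$ that are congruent modulo $\p$. That is the case for $h(x_{i,r})$ and $h(x_{i,s})$.

Finally, the sequence $0\to O\to K\to\bigoplus_\p K/O_\p$ is exact. By Theorem~\ref{th:flat}, it remains exact after tensoring with $\cO_{\widetilde Z}$. Taking global sections on the noetherian scheme $\widetilde Z$, we get $\cB=\bigcap\cB_\p$.
\end{proof}

Now let $\mathsf Q$ be a finite quiver without loops, with vertex set $I$. Let $\g$ be the symmetric Kac--Moody algebra for which $m_{ij}$ is the number of edges between $i$ and $j$. Let $\cA$ be the algebra attached in \cite{BFN1} to the group $\prod_i\mathrm{GL}_{d_i}$ acting on the space of representations of $\mathsf Q$ of dimension $d$. The Coulomb branch is $\mathcal M_C(\mathsf Q,d)=\Spec\cA$. It does not depend on the orientation \cite[Section~6]{BFN1}. So we order $I$, and we let all arrows go from a smaller vertex to a larger one.

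We only need the following properties of $\cA$.

\begin{prop}[{\cite[Sections~4--6]{BFN1}}]\label{prop:BFN}
The algebra $\cA$ is a finitely generated normal domain, flat over $O^\Sym$. Let $\widetilde\cA=\cA\otimes_{O^\Sym}O$. There is an $\Sym$-equivariant isomorphism of $K$-algebras $\widetilde\cA\otimes_OK\simeq K[u_{i,r}^{\pm1}]$, where $\Sym$ permutes the variables. In the three cases of Proposition~\ref{prop:ring}, with $i<j$ in the last one, it identifies $\widetilde\cA_\p$ with
\begin{enumerate}[label=(\alph*)]
\item $O_\p[u^{\pm1}]$;
\item $O_\p\big[u^{\pm1},\,(u_{i,r}-u_{i,s})/(x_{i,r}-x_{i,s})\big]$;
\item $\bigoplus_\lambda O_\p\,\xi^{m_{ij}\max(0,\,\lambda_{i,r}-\lambda_{j,s})}\,u^\lambda$.
\end{enumerate}
\end{prop}

The isomorphism is the localization map $\mathbf z^*(\iota_*)^{-1}$ of \cite[Section~5]{BFN1}. Case (b) is the computation of \cite{BFM} for $\mathrm{GL}_2$ and the zero representation. Case (c) is the computation of \cite[Section~4]{BFN1} for a torus acting with weight $\xi$ and multiplicity $m_{ij}$.

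\begin{teo}\label{th:coulomb}
For every quiver $\mathsf Q$ without loops and every $d$, there is an isomorphism
$$\mathcal M_C(\mathsf Q,d)\simeq\Spec\C[Z^d]$$
over $\A^d$. The induced map $Z^d\to\mathcal M_C(\mathsf Q,d)$ is an open immersion, and the complement of its image has codimension at least two.
\end{teo}

\begin{proof}
We identify $K[y^{\pm1}]$ with $K[u^{\pm1}]$ by
$$y_{i,r}=u_{i,r}\,h_i(x_{i,r}),\qquad h_i(t)=\prod_{j>i}\prod_{s=1}^{d_j}(x_{j,s}-t)^{m_{ij}}.$$
This identification is $\Sym$-equivariant. Let us check that $\cB_\p=\widetilde\cA_\p$ for every $\p$ of height one.

In case (a), all the $h_k(x_{k,n})$ are units of $O_\p$. In case (b) they are also units, and $h_i(x_{i,r})\equiv h_i(x_{i,s})$ modulo $\p$. In case (c), with $m=m_{ij}=m_{ji}$, the element $h_i(x_{i,r})$ is $\xi^m$ times a unit and the other $h_k(x_{k,n})$ are units. So, up to a unit of $O_\p$,
$$\xi^{-m\min(\lambda_{i,r},\,\lambda_{j,s})}\,y^\lambda=\xi^{m\max(0,\,\lambda_{i,r}-\lambda_{j,s})}\,u^\lambda.$$
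The two rings therefore agree in all cases.

Since $\widetilde\cA$ is flat over $O$, it is the intersection of the $\widetilde\cA_\p$. By Proposition~\ref{prop:ring}, we get $\widetilde\cA=\cB$. Taking $\Sym$-invariants gives $\cA=\C[Z^d]$.

The map $Z^d\to\Spec\cA$ is birational. It is injective on closed points, because regular functions separate the points of $Z^d$ (see section~2). Its target is normal, so it is an open immersion by Zariski's main theorem. If the complement contained a prime divisor $E$, then the normal affine variety $\Spec\cA$ would have a rational function with a pole along $E$ and no other pole. This function would belong to $\C[Z^d]$ but not to $\cA$.
\end{proof}

\begin{cor}
If $\g$ is symmetric, then $\C[Z^d]$ is finitely generated, $Z^d$ has a symplectic form, and the affine closure of $Z^d$ has symplectic singularities.
\end{cor}

\begin{proof}
Coulomb branches are affine varieties \cite{BFN1} with symplectic singularities \cite{Be}. By Theorems~\ref{th:flat} and \ref{th:coulomb}, $Z^d$ is an open subset of the smooth locus of one of them.
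\end{proof}

Since the quiver is arbitrary, framings can be absorbed by adding a vertex, as in a well-known construction of W.~Crawley-Boevey. For $k\in\N^I$, let $\mathcal M_C(\mathsf Q,d,k)$ be the Coulomb branch with framing $k$. Let $\mathsf Q^k$ be the quiver obtained from $\mathsf Q$ by adding one vertex, with $k_i$ arrows from it to each $i\in I$.

\begin{cor}\label{cor:framed}
The variety $\mathcal M_C(\mathsf Q,d,k)\times\C\times\C^*$ is the affine closure of the space of based maps of degree $(d,1)$ to the flag scheme attached to $\mathsf Q^k$.
\end{cor}

\begin{proof}
The gauge group of $(\mathsf Q^k,(d,1))$ is the direct product of $\prod_{i\in I}\mathrm{GL}_{d_i}$ and of the group $\C^*$ of scalars. The first factor acts by the framed representation, and the second one acts trivially. Coulomb branches are compatible with products, and that of $(\C^*,0)$ is $\C\times\C^*$ \cite[Section~3]{BFN1}. We conclude by Theorem~\ref{th:coulomb}.
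\end{proof}

\section{A result on Bott--Samelson coordinates}

It remains to prove the statement used in Lemma~\ref{lem:contact}. This section depends only on the notation of section~2.

\begin{prop}\label{prop:lc}
For every $w\in W$, the pair $\big(C_w,\sum_i\operatorname{div}g_i\big)$ is log canonical.
\end{prop}

\begin{rem}
This statement is not new. In finite type, it is equivalent to the case of $G/B$ in \cite[Theorem~3.1]{Pa}, which is proved with Bott--Samelson resolutions. See also the work of S.~Kumar and K.~Schwede on Richardson varieties \cite{KS}. The short proof below rests on the recursion behind A.~Knutson's computation of the initial term of $\prod g_i$ \cite{Kn}.
\end{rem}

Let $\rho=\sum_i\varpi_i$, and let $\sigma_\rho=\prod_i\sigma_i\in V(\rho)^\vee$ be the weight vector dual to $v_\rho$. For $1\leq k\leq\ell+1$, we put
$$G_k=\sigma_\rho\big(b_{i_k}(z_k)\cdots b_{i_\ell}(z_\ell)v_\rho\big)\in\C[z_k,\dots,z_\ell].$$
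Thus $G_1=\prod g_i$ and $G_{\ell+1}=1$.

\begin{lem}\label{lem:rec}
For $k\leq\ell$, we have $G_k=z_kG_{k+1}+H_k$ with $H_k\in\C[z_{k+1},\dots,z_\ell]$.
\end{lem}

\begin{proof}
Let $i=i_k$. The weight spaces of $V(\rho)$ with weights in $\rho-\Z\alpha_i$ form a direct summand for $\varphi_i(\mathrm{SL}_2)$, whose complement is the sum of the other weight spaces. Since $\langle\alpha_i^\vee,\rho\rangle=1$, this summand is the standard representation, with basis $v_\rho$, $f_iv_\rho$. If $\tau$ is the weight vector dual to $f_iv_\rho$, we get $\sigma_\rho\circ b_i(z_k)=z_k\sigma_\rho-\tau$. We evaluate this linear form on $b_{i_{k+1}}(z_{k+1})\cdots b_{i_\ell}(z_\ell)v_\rho$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lc}]
By Lemma~\ref{lem:rec}, no $G_k$ is zero. By the change of variables formula on a log resolution, the proposition is equivalent to the local integrability of $|G_1|^{-2c}$ for all $0<c<1$.

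Fix such a $c$ and a disc $\Delta\subset\C$. The integral of $|z-a|^{-2c}$ over $\Delta$ is bounded by a constant $M$ that does not depend on $a\in\C$. At every point $(z_{k+1},\dots,z_\ell)$ where $G_{k+1}\neq0$, Lemma~\ref{lem:rec} then gives
$$\int_{z_k\in\Delta}|G_k|^{-2c}=|G_{k+1}|^{-2c}\int_{z_k\in\Delta}\Big|z_k+\frac{H_k}{G_{k+1}}\Big|^{-2c}\leq M\,|G_{k+1}|^{-2c}.$$
Integrating successively in $z_1,\dots,z_\ell$, we find that the integral of $|G_1|^{-2c}$ over $\Delta^\ell$ is at most $M^\ell$.
\end{proof}

\begin{thebibliography}{FKMM}

\bibitem[BPGR]{BPGR} N.~Bardy-Panse, S.~Gaussent and G.~Rousseau, \emph{Macdonald's formula for Kac--Moody groups over local fields}, Proc. Lond. Math. Soc. 119 (2019).

\bibitem[Be]{Be} G.~Bellamy, \emph{Coulomb branches have symplectic singularities}, Lett. Math. Phys. 113 (2023).

\bibitem[BFM]{BFM} R.~Bezrukavnikov, M.~Finkelberg and I.~Mirkovi\'c, \emph{Equivariant homology and $K$-theory of affine Grassmannians and Toda lattices}, Compos. Math. 141 (2005).

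\bibitem[BNS]{BNS} A.~Bouthier, B.~C.~Ng\^o and Y.~Sakellaridis, \emph{On the formal arc space of a reductive monoid}, Amer. J. Math. 138 (2016).

\bibitem[BV]{BV} A.~Bouthier and E.~Vasserot, \emph{On the geometric Satake equivalence for Kac--Moody groups}, preprint, 2025.

\bibitem[BDF]{BDF} A.~Braverman, G.~Dobrovolska and M.~Finkelberg, \emph{Gaiotto--Witten superpotential and Whittaker D-modules on monopoles}, Adv. Math. 300 (2016).

\bibitem[BFG]{BFG} A.~Braverman, M.~Finkelberg and D.~Gaitsgory, \emph{Uhlenbeck spaces via affine Lie algebras}, in The unity of mathematics, Progr. Math. 244, Birkh\"auser, 2006.

\bibitem[BFK]{BFK} A.~Braverman, M.~Finkelberg and D.~Kazhdan, \emph{Affine Gindikin--Karpelevich formula via Uhlenbeck spaces}, in Contributions in analytic and algebraic number theory, Springer, 2012.

\bibitem[BFN1]{BFN1} A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).

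\bibitem[BFN2]{BFN2} A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Coulomb branches of 3d $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian}, Adv. Theor. Math. Phys. 23 (2019).

\bibitem[dFEI]{dFEI} T.~de Fernex, L.~Ein and S.~Ishii, \emph{Divisorial valuations via arcs}, Publ. Res. Inst. Math. Sci. 44 (2008).

\bibitem[Dr]{Dr} V.~Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem[ELM]{ELM} L.~Ein, R.~Lazarsfeld and M.~Musta\c t\u a, \emph{Contact loci in arc spaces}, Compos. Math. 140 (2004).

\bibitem[Fi]{Fi} M.~Finkelberg, \emph{Double affine Grassmannians and Coulomb branches of 3d $\mathcal N=4$ quiver gauge theories}, Proceedings of the ICM, Rio de Janeiro, 2018.

\bibitem[FKMM]{FKMM} M.~Finkelberg, A.~Kuznetsov, N.~Markarian and I.~Mirkovi\'c, \emph{A note on a symplectic structure on the space of $G$-monopoles}, Comm. Math. Phys. 201 (1999).

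\bibitem[Ka]{Ka} M.~Kashiwara, \emph{The flag manifold of Kac--Moody Lie algebra}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

\bibitem[Kn]{Kn} A.~Knutson, \emph{Frobenius splitting, point-counting, and degeneration}, arXiv:0911.4941.

\bibitem[Ku]{Ku} S.~Kumar, \emph{Kac--Moody groups, their flag varieties and representation theory}, Progr. Math. 204, Birkh\"auser, 2002.

\bibitem[KS]{KS} S.~Kumar and K.~Schwede, \emph{Richardson varieties have Kawamata log terminal singularities}, Int. Math. Res. Not. (2014).

\bibitem[MV]{MV} I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).

\bibitem[Mu]{Mu} M.~Musta\c t\u a, \emph{Singularities of pairs via jet schemes}, J. Amer. Math. Soc. 15 (2002).

\bibitem[Pa]{Pa} B.~Pasquier, \emph{Klt singularities of horospherical pairs}, Ann. Inst. Fourier 66 (2016).

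\end{thebibliography}
\end{document}
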